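\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]

\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bG}{\mathbf G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\holim}{holim}

\begin{document}

\title{Weights in the homology of arbitrary affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
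\maketitle

Fix a connected reductive group $G$ over $\C$, with Lie algebra $\g$ and maximal torus $A$, and put $F=\C((\epsilon))$. A point $y\in X_*(A)\otimes\R$ and a real number $t$ determine a parahoric subgroup $\bG_y$ of $\bG=G(F)$ and a Moy--Prasad lattice $\g_{y,t}$ in $\g(F)$. To a regular semisimple element $\gamma\in\g(F)$ we attach the ind-variety
\[
\cF_y(t,\gamma)=\{g\in\bG/\bG_y:\Ad(g^{-1})\gamma\in\g_{y,t}\}.
\]
For $t=0$ these are the affine Springer fibers of Kazhdan and Lusztig \cite{KL}. General $t$ was introduced in \cite{GKM2}.

Since $\cF_y(t,\gamma)$ is a union of projective varieties, its rational homology $H_i$ is a limit of mixed Hodge structures with weights $\ge -i$. Goresky, Kottwitz and MacPherson conjectured, for $t=0$, that $-i$ is the only weight \cite{GKM1}. They proved this, for all $t$, when all roots have the same valuation on $\gamma$ \cite{GKM2}. In this paper we make no hypothesis on $\gamma$. We show that purity holds up to an error which vanishes in their case and which is always bounded in terms of the rank of $G$.

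The error is measured by the following invariant. Let $T$ be the centralizer of $\gamma$, and let $s_0<s_1<\dots<s_k$ be the distinct values of $\val\alpha(\gamma)$ as $\alpha$ runs over the roots of $T$ over $\bar F$. The roots with $\val\alpha(\gamma)\ge s_j$ are those of a twisted Levi subgroup $G_j\supset T$. Let $\rho_j$ be the $F$-rank of the derived group of $G_j$, that is, the number of Galois orbits on the nodes of its Dynkin diagram. Put
\[
d(\gamma)=\rho_1+\dots+\rho_k.
\]
The term $\rho_0$ is omitted. Thus $d(\gamma)=0$ exactly when all root valuations agree. If $G$ has semisimple rank $r$, then $\rho_j\le r-j$, so $d(\gamma)\le r(r-1)/2$.

\begin{theorem}\label{A}
For every regular semisimple $\gamma$ and all $y,t,i$, the weights of $H_i(\cF_y(t,\gamma),\Q)$ lie between $-i$ and $-i+d(\gamma)$.
\end{theorem}

The dimension of the fiber tends to infinity when $\gamma$ is multiplied by powers of $\epsilon$, while $d(\gamma)$ does not change.

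For $GL(n)$ the equivalued fibers are paved by affine spaces \cite{GKM2}, so their homology is both pure and of Tate type. The second property holds in general.

\begin{theorem}\label{B}
Let $G=GL(n)$. For every regular semisimple $\gamma$ and all $y,t,i$, the only non-zero Hodge numbers of $H_i(\cF_y(t,\gamma),\Q)$ are of type $(p,p)$.
\end{theorem}

As an example, take a plane branch with Puiseux characteristic $(\beta_0;\beta_1,\dots,\beta_g)$, and put $e_j=\gcd(\beta_0,\dots,\beta_j)$. The compactified Jacobian of a rational curve having this branch as its only singularity is universally homeomorphic to a connected component of an affine Springer fiber for $GL(\beta_0)$ \cite{La}. Its cohomology $H^i$ is therefore of Tate type, with weights between $i-\sum_{j\ge1}(e_j-1)$ and $i$. This sum is smaller than the multiplicity $\beta_0$.

Beyond the equivalued case, purity has been proved for particular families. These include split elements for $PGL(3)$ \cite{Luc} and $GL(4)$ \cite{Ch1}, and several classes of plane branches \cite{Pi,GMO}. Chen \cite{Ch2} has reformulated the conjecture in terms of intermediate extensions, and Yun \cite{Yun} has studied the pure part of the cohomology for general $\gamma$. For $GL(n)$, point counts and motivic classes have been studied in \cite{KT,Ob,Mot}. These are alternating sums, so they determine neither the degree in which a weight occurs nor whether non-Tate classes cancel. The work closest to ours is that of Tsai \cite{Ts}. He describes affine Springer fibers, up to stratification, in terms of those of twisted Levi subgroups and a finite list of auxiliary varieties.

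Both theorems come from one geometric result, stated in \ref{resolution}. It resolves the homology of $\cF_y(t,\gamma)$, in $\rho_1$ steps, by the homology of affine Springer fibers for $G_1$ with coefficients in the cohomology of Hessenberg varieties. The terms are indexed by the cells of an alcove for $G_1$. For equivalued $\gamma$ there is one cell, and we recover the filtration given by the Hessenberg paving of \cite{GKM2}. In general the Hessenberg varieties are singular, and we must bound their own failure of purity. We show that a cell of dimension $p$ loses at most $\rho_1-p$ in this way, so the total loss is $\rho_1$. In order to iterate, we allow non-split groups and non-constant coefficients in the body of the paper.

Several of the ideas come from $p$-adic harmonic analysis. The cancellation in \ref{vanishing} is a geometric form of the argument behind the homogeneity theorems of Waldspurger \cite{Wa} and DeBacker \cite{DB}; see \cite{AK} for descent to a centralizer. Resolutions indexed by a building go back to Schneider and Stuhler \cite{SS}, and the use of convexity here is modelled on \cite{BKV}. The functors of \ref{resind} are of the kind studied by Lusztig and Yun \cite{LY}, and the sheaves they produce are related to Lusztig's antiorbital complexes \cite{Lus}.

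We do not decide the purity conjecture itself, and we do not claim that the bound $d(\gamma)$ is attained. The proofs use Hodge theory and singular supports, and we do not treat positive characteristic.

\section{Weights and exponential sums}

\subsection{Mixed Hodge modules}\label{mhm}
Unless we say ``complex of sheaves'', a \emph{complex} is an object of the bounded derived category of mixed Hodge modules \cite{Sa}. We use the six operations on varieties and on quotient stacks, together with their $\infty$-categorical enhancement \cite{Tu}. The enhancement lets us form finite homotopy limits. A morphism is invertible if it is so on the underlying complexes of sheaves.

A \emph{twist} of $\cK$ means $\cK[2d](d)$ for some $d\in\Z$. The property of having weights $\ge w$ is preserved by twists, extensions, smooth pullback, $f_*$ and $f^!$. Over a point it means that $H^j$ has weights $\ge j+w$ for all $j$.

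\subsection{Homology of ind-varieties}\label{defect}
Let $\cK$ be a complex on an ind-variety $Z$. We write $C(Z,\cK)$ for the direct limit, over closed subvarieties $Z'\subset Z$ of finite type, of the dual of $R\Gamma_c(Z',\cK)$. When $Z$ is ind-projective and $\cK=\Q$, its homology is the usual homology of $Z$.

We say that such an object $C$ has \emph{defect $\le m$} if $H_i(C)$ has weights $\le -i+m$ for all $i$. This property is preserved by twists, extensions and filtered direct limits. If $C$ has defect $\le m$, then $C[p]$ has defect $\le m+p$.

\subsection{Exponential sums}\label{exp}
Suppose that we are also given a function $f:Z\to\mathbf A^1$. Define $C(Z,\cK,f)$ in the same way, replacing $R\Gamma_c(Z',\cK)$ by the unipotent vanishing cycles of $f_!(\cK|_{Z'})$ at $0$. We normalize these so that $C(Z,\cK,0)=C(Z,\cK)$. A closed subset and its complement give a distinguished triangle. We need two further properties.
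\begin{enumerate}
\item Suppose that $Z$ is of finite type and maps to a variety $S$. Suppose that each fiber carries an action of $\mathbf G_a$ for which $\cK$ is equivariant and $f(a\cdot z)=f(z)+a$. Then $C(Z,\cK,f)=0$.
\item Suppose that $Z\to S$ is a vector bundle, that $\cK$ comes from $S$, and that $f$ is linear on the fibers. Then $C(Z,\cK,f)$ is a twist of $C(S_0,\cK)$, where $S_0$ is the locus over which $f$ vanishes.
\end{enumerate}
In (1), the direct image of $\cK$ on $S\times\mathbf A^1$ is constant along $\mathbf A^1$, so $f_!\cK$ is constant. Property (2) follows by applying (1) over $S\setminus S_0$. We refer to (2) as \emph{summing over} the fiber variable.

For complexes of sheaves there is a version with parameters. One takes the direct image with proper supports from the closed set $\{\operatorname{Re}f\ge0\}$. It commutes with base change and has the same properties.

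\section{Convex subsets of buildings}

\subsection{Two kinds of buildings}\label{buildings}
We use the Bruhat--Tits building of a simply connected semisimple group over $F$, with $\Delta$ a closed alcove.

We also use the \emph{vector building} of a connected reductive group $H$ over $\C$. Its points are the $\R$-filtrations of the representations of $H$ that are defined by real cocharacters. In this case we fix a faithful self-dual representation and a large number $R$, and we keep only the convex set of points whose weights on that representation lie in $[-R,R]$. We let $\Delta$ be the part of a closed Weyl chamber lying in this set, and we call its conjugates alcoves too.

In both cases subdivide $\Delta$ into convex polyhedral \emph{cells}. The conjugates of a cell $\sigma$ form a partial flag variety $\mathrm{Fl}_\sigma$, which is ind-projective in the first case \cite{PR} and projective in the second. Call a subset $\Sigma$ of the building \emph{algebraic} if it is a closed union of conjugates of cells and if, for each $\sigma$, the conjugates of $\sigma$ in $\Sigma$ form a projective subvariety $\Sigma_\sigma\subset\mathrm{Fl}_\sigma$. When $\sigma$ is a face of $\tau$ there is a map $\Sigma_\tau\to\Sigma_\sigma$.

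\subsection{Convex sets are acyclic}\label{acyclic}
\emph{If $\Sigma$ is non-empty, convex and algebraic, then $\holim_\sigma R\Gamma(\Sigma_\sigma,\Q)=\Q$.}

Give each $\Sigma_\sigma$ its classical topology, and glue the spaces $\Sigma_\sigma\times\bar\sigma$ to a compact space $|\Sigma|$, as in \cite{Mi}. The proper map $|\Sigma|\to\Delta$ shows that the homotopy limit is $R\Gamma(|\Sigma|,\Q)$.

After conjugating we may suppose that $\Delta$ contains a point $x_0$ of $\Sigma$. Filter $|\Sigma|$ by the relative position of alcoves with respect to $\Delta$, using a total order that refines the Bruhat order. The first stratum is the convex set $\Sigma\cap\Delta$. Any other stratum maps to a Schubert cell. Its fiber over an alcove $\Delta'$ is $K\setminus D$, where $K=\Sigma\cap\Delta'$ and $D$ is the part of $K$ lying on walls of $\Delta'$ that separate it from $\Delta$.

Work in an apartment containing $\Delta$ and $\Delta'$, and take a ray from $x_0$ that meets $K$. By the convexity of $\Sigma$, it meets $K$ in a closed segment beginning at the point where the ray enters $\Delta'$. That point lies in $D$. Either the whole segment lies in $D$, or no other point of it does. So every ray meets $K\setminus D$ in a half-open segment or not at all. Projecting to the sphere of directions, we find that $H^*_c(K\setminus D)=0$. Hence only the first stratum contributes.

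\subsection{Families of convex sets}\label{families}
Let $Z$ be a variety, and let $Z_\sigma\subset Z\times\mathrm{Fl}_\sigma$ be closed subvarieties of finite type. Suppose that their fibers over each point of $Z$ form a non-empty convex algebraic set. Write $p_\sigma:Z_\sigma\to Z$ for the projections. By \ref{acyclic} and proper base change, any complex $\cK$ on $Z$ satisfies
\[
\cK\simeq\holim_\sigma p_{\sigma*}p_\sigma^*\cK .
\]
Filtering by the dimension of cells, we see that $\cK$ has a finite filtration with graded pieces
\[
\bigoplus_{\dim\sigma=p}p_{\sigma*}p_\sigma^*\cK[-p]\qquad(0\le p\le\dim\Delta).
\]
Dually, $C(Z,\cK,f)$ has a filtration with graded pieces $\bigoplus_{\dim\sigma=p}C(Z_\sigma,\cK,f)[p]$.

\section{Graded Lie algebras}

\subsection{Notation}\label{graded}
Let $\fl=\bigoplus_{r\in\R/\Z}\fl(r)$ be a graded semisimple Lie algebra over $\C$, with a non-degenerate invariant form $B$ of degree $0$. Let $H$ be a connected reductive group with Lie algebra $\fl(0)$, acting compatibly on $\fl$. Fix $s$, and put $V=\fl(s)$ and $V^*=\fl(-s)$.

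A point $\mu$ of the vector building of $H$ defines a parabolic subgroup $P_\mu$. It also defines subspaces $V^{\mu\ge c}\supset V^{\mu>c}$, with quotient $V^{\mu=c}$, and likewise for $V^*$. The cone $\cN$ of nilpotent elements of $V$ is the union of the subspaces $V^{\mu\ge1}$.

We use the graded Jacobson--Morozov theorem (see \cite{LY}) in the following form.

(JM) \emph{Let $Y\in\fl$ be a non-zero homogeneous nilpotent element. There is a rational cocharacter $h$ of $H$ for which $Y$ has weight $2$ and the centralizer of $Y$ has weights $\ge0$. If $Y$ is a weight vector for a given cocharacter of $H$, we may take $h$ to commute with it.}

We fix a central torus $S\subset H$ acting trivially on $V$, and we let $\rho$ be the rank of $H/S$.

\subsection{Restriction and induction}\label{resind}
Let $j:V^{\mu\ge c}\to V$ be the inclusion and $\pi:V^{\mu\ge c}\to V^{\mu=c}$ the projection. For an $H$-equivariant complex $\cK$ on $V$ put
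\[
\Res_{\mu,c}\cK=\pi_!j^*\cK.
\]
This complex is equivariant for the Levi quotient of $P_\mu$. In the other direction, let $\cM$ be such an equivariant complex on $V^{\mu=c}$. We define $\Ind_{\mu,c}\cM$ by pulling $\cM$ back to $H\times^{P_\mu}V^{\mu\ge c}$ and taking the direct image under the proper map to $V$. Induction preserves the property of having weights $\ge w$. The stalk of $\Ind_{\mu,c}\Q$ at $v$ is the cohomology of the possibly singular Hessenberg variety
\[
\Hess(\mu,c,v)=\{h\in H/P_\mu:h^{-1}v\in V^{\mu\ge c}\}.
\]

Say that $\cK$ is \emph{$m$-bounded} if $\Res_{\mu,c}\cK$ has weights $\ge-m$ for all $\mu$ and all $c>0$. This condition involves only the restriction of $\cK$ to $\cN$.

An equivariant complex on an $H$-stable open subset of $V$ has \emph{nilpotent singular support} if $Y$ is nilpotent for every point $(v,Y)\in V\times V^*$ of its singular support. Equivariance also forces $[v,Y]=0$.

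If $c<0$, then \emph{$\Ind_{\mu,c}\cM$ has nilpotent singular support}. Indeed, it is the direct image of a complex on $H/P_\mu\times V$ which, over $hP_\mu$, is invariant under translation by $hV^{\mu>c}$. By \cite[5.4.4]{KS}, every covector in its singular support is conjugate to one annihilating $V^{\mu>c}$. Such a covector lies in $(V^*)^{\mu\ge-c}$, and is therefore nilpotent.

\subsection{A resolution on the nilpotent cone}\label{finite}
\emph{Let $\cP$ be an $H$-equivariant complex of sheaves on $V$ supported on $\cN$. Then $\cP$ has a filtration with at most $\rho+1$ graded pieces, each a direct sum of shifts of complexes $\Ind_{\mu,1}\Res_{\mu,1}\cP$ with $\mu$ rational.}

Consider triples $(n,v,Y)\in\cN\times V\times V^*$, with the function $f=B(Y,n-v)$ and the complex $\cP$ pulled back from the variable $v$. We form the exponential sum with parameter $n$. Summing first over $Y$ shows that the result is a shift of $\cP$.

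We now compute it in another way, using the vector building of $H/S$, which has dimension $\rho$. The set $\Omega_n=\{\mu:n\in V^{\mu\ge1}\}$ is non-empty and convex. The function $d_Y(\mu)=\sup\{c:Y\in(V^*)^{\mu\ge c}\}$ is concave. Put
\[
m(n,Y)=\sup_{\mu\in\Omega_n}\min(d_Y(\mu),-1).
\]
In any one apartment this is a linear programming problem, and only finitely many such problems occur. Hence $m$ takes finitely many values, and the supremum is attained in a bounded region independent of $(n,Y)$. We take the truncation in \ref{buildings} large enough to contain this region. We take the cells fine enough that all the convex sets below are algebraic. The sets $\{m\ge-1-c\}$ are then closed, being images under proper maps.

We claim that the stratum $\{m=-1-c\}$ contributes zero when $c>0$. Apply \ref{families} to the convex set where the supremum is attained. It suffices to fix $n$ and a cell containing a point $\mu\in\Omega_n$, and to consider the pairs $(v,Y)$ for which $d_Y$ attains on this cell its maximum $-1-c$ over $\Omega_n$. Split the filtration $\mu$. Let $\bar n$ and $\bar Y$ be the components of $n$ and $Y$ of weights $1$ and $-1-c$. By concavity, being a maximum is a local condition at $\mu$, so it depends on $Y$ only through $\bar Y$. We fix $\bar Y$ as well.

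The element $\bar Y$ is nilpotent, since its weight is not zero. If it commuted with $\bar n$, then (JM) would give a direction $h$ in which we could move $\mu$, staying in $\Omega_n$ and increasing $d_Y$. So $[\bar Y,\bar n]\ne0$, and there is $\xi\in\fl(0)$ of weight $c$ with $B([\xi,\bar Y],\bar n)=1$. The group $\exp(a\xi)$ acts on the pairs $(v,Y)$, fixes $\bar Y$, and adds $a$ to $f$. The claim follows from \ref{exp}(1).

There remains the stratum $\{m=-1\}$. Apply \ref{families} to the sets $\{\mu\in\Omega_n:d_Y(\mu)\ge-1\}$. In the term attached to a cell containing $\mu$, we have $n\in V^{\mu\ge1}$, and $Y$ runs over $(V^*)^{\mu\ge-1}$. Summing over $Y$ imposes the condition $v-n\in V^{\mu>1}$. So this term is a shift of $\Ind_{\mu,1}\Res_{\mu,1}\cP$, as required.

\subsection{Monodromy}\label{monodromy}
A complex of sheaves on $V$ is \emph{monodromic} if its cohomology sheaves are locally constant along the orbits of the scaling action of $\C^\times$. Going once around $\C^\times$ defines an automorphism $\theta$ of every monodromic complex. It commutes with all morphisms, and with $\Res$ and $\Ind$.

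\emph{For $\cP$ as in \ref{finite} there is an integer $a>0$ such that $(\theta^a-1)^{\rho+1}=0$ on $\cP$.}

Indeed, for rational $\mu$ some multiple $a\mu$ is a cocharacter that is central in the Levi quotient of $P_\mu$. It acts on $V^{\mu=1}$ by the $a$-th power of scaling. Hence $\Res_{\mu,1}\cP$ and its induction are monodromic with $\theta^a=1$. Now if a natural endomorphism of the identity functor vanishes on two terms of a distinguished triangle, its square vanishes on the third. More generally the exponents of nilpotence add, and the assertion follows from \ref{finite}.

\subsection{Weights of restrictions}\label{weights}
\emph{Let $\cG$ be an $H$-equivariant complex on an $H$-stable open subset $U\supset\cN$ of $V$. If $\cG$ has weights $\ge-m$ and nilpotent singular support, then it is $(m+\rho)$-bounded.}

The weight-graded pieces of the perverse cohomology of $\cG$ again have nilpotent singular support. So we may suppose that $\cG$ is a pure Hodge module of weight $w$. We must show that $\Res_{\mu,c}\cG$ has weights $\ge w-\rho$ when $c>0$. We may take $\mu$ to be a cocharacter and $c$ to be an integer.

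Let $e$ be a sufficiently divisible positive integer. Let $\tilde\cG$ be the pullback of $\cG$ by $(v,a)\mapsto a^ev$, defined on an open subset of $V\times\C^\times$. Let $\cG^{\mathrm{sp}}$ be its nearby cycles at $a=0$, a mixed Hodge module on $V$. This is Verdier's specialization \cite{Ve}.

If $(v,Y)$ lies in the singular support of $\cG$, then $Y$ is nilpotent and commutes with $v$, so $B(v,Y)=0$. Thus $\tilde\cG$ is locally constant in the variable $a$ \cite[5.4.5]{KS}. It follows that the perverse sheaf underlying $\cG^{\mathrm{sp}}$ is monodromic and agrees with $\cG$ near the origin, and that the monodromy of the nearby cycles is $\theta^{\pm e}$.

The Fourier--Sato transform of $\cG^{\mathrm{sp}}$ is supported on the nilpotent cone of $V^*$, by \cite[5.5.5]{KS}. This transform is an equivalence and is compatible with $\theta$. So \ref{monodromy}, applied to $V^*$, shows that the monodromy of $\cG^{\mathrm{sp}}$ is unipotent, with logarithm $N$ satisfying $N^{\rho+1}=0$. The weight filtration on the nearby cycles of a pure Hodge module is the monodromy filtration \cite{Sa}. Here it is centered at $w$, and therefore $\cG^{\mathrm{sp}}$ has weights $\ge w-\rho$.

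Apply Braden's theorem \cite{Br} to the action $b\mapsto b^{-c}\mu(b)$ of $\mathbf G_m$ on $V$. The theorem applies because the simple constituents of $\cG^{\mathrm{sp}}$ are weakly equivariant for this action. It gives
\[
\Res_{\mu,c}\cG^{\mathrm{sp}}\simeq\pi'_*j'^!\cG^{\mathrm{sp}},
\]
where $j'$ and $\pi'$ are the inclusion and projection for the opposite half-space $V^{\mu\le c}$. Hence $\Res_{\mu,c}\cG^{\mathrm{sp}}$ has weights $\ge w-\rho$.

It remains to see that $\Res_{\mu,c}\cG^{\mathrm{sp}}\simeq\Res_{\mu,c}\cG$. Since $c>0$, the subspace $V^{\mu\ge c}$ is a cone contained in $\cN\subset U$. The local constancy in $a$ then shows that the base change maps comparing nearby cycles with $j^*$ and with $\pi_!$ are invertible. So $\Res_{\mu,c}\cG^{\mathrm{sp}}$ is the complex of nearby cycles of the pullback of $\Res_{\mu,c}\cG$ by $(v,a)\mapsto a^ev$. On $V^{\mu=c}$ this scaling is the action of $\mu(a^{e/c})$. By equivariance the pullback is constant in $a$, and its nearby cycles are $\Res_{\mu,c}\cG$.

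\subsection{Passing to a centralizer}\label{slice}
Let $v_0\in V$ be semisimple, with centralizer $\fl_{v_0}$. Let $\fl'$ be the derived algebra of $\fl_{v_0}$, and put $V'=\fl'(s)$. Let $U$ be the set of $u\in V'$ such that $\ad(v_0+u)$ is invertible on $\fl/\fl_{v_0}$. It is open and contains the nilpotent cone of $V'$.

\emph{If an equivariant complex $\cM$ on $V$ has weights $\ge-m$ and nilpotent singular support, then so does its pullback by $i:U\to V$, $i(u)=v_0+u$.}

Let $(v_0+u,Y)$ lie in the singular support of $\cM$. Then $Y$ commutes with $v_0+u$, so it lies in $\fl_{v_0}$. Being nilpotent, it lies in $\fl'(-s)=(V')^*$. In particular $i$ is non-characteristic. By \cite[5.4.13]{KS}, $i^*\cM$ has nilpotent singular support and is a twist of $i^!\cM$. The second fact gives the bound on weights.

\section{A resolution for affine Springer fibers}

\subsection{Moy--Prasad filtrations}\label{mp}
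In this section $G$ is a non-trivial simply connected semisimple group over $F$, not necessarily split. We write $\bG=G(F)$, we write $\g$ for its Lie algebra over $F$, and we let $\cB$ be its building. For $x\in\cB$ we have the stabilizer $\bG_x$, its reductive quotient $H_x$, and the filtrations $\bG_{x,r}$ and $\g_{x,r}$ of \cite{MP}. Put $\g_x(r)=\g_{x,r}/\g_{x,r+}$.

Identifying $\g_x(r)$ with $\g_x(r+1)$ by means of $\epsilon$, we obtain a graded Lie algebra as in \ref{graded}, with $H=H_x$. The directions at $x$ in $\cB$ form the vector building of $H_x$. Let $B$ be the constant term of the Killing form of $\g$. The annihilator of $\g_{x,r}$ for $B$ is $\g_{x,(-r)+}$.

An apartment decomposes $\g$ into affine root spaces, among which we include those with gradient $0$. The lattice $\g_{x,r}$ is the product of the spaces for affine roots $\psi$ with $\psi(x)\ge r$. Consequently the function $d_Y(x)=\sup\{r:Y\in\g_{x,r}\}$ is concave on $\cB$, for each $Y\in\g$.

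Let $y\in\cB$ and $t\in\R$, and let $\cK$ be an $H_y$-equivariant complex on $\g_y(t)$. It gives a complex on $\cF_y(t,\gamma)$, whose stalk at $g$ is the stalk of $\cK$ at the image of $\Ad(g^{-1})\gamma$. We put
\[
C^G(y,t,\gamma;\cK)=C(\cF_y(t,\gamma),\cK).
\]
We identify $\bG/\bG_y$ with the orbit of $y$, and transport $\cK$ to $\g_{y'}(t)$ for each $y'$ in that orbit.

\subsection{The leading term of $\gamma$}\label{leading}
Let $\gamma\in\g$ be regular semisimple, and let $s=s_0$ be its smallest root valuation. Let $G_1$ be the twisted Levi subgroup whose roots are those of valuation $>s$; it is $T$ if there are none. Let $G'$ be the simply connected cover of its derived group. Write $\gamma=\gamma_0+\gamma_1$, with $\gamma_0$ central in the Lie algebra of $G_1$ and $\gamma_1\in\g'$.

All roots of $G'$ have valuation $>s$ on $\gamma_1$, and all other roots have valuation $s$ on $\gamma_0$. Let $\rho$ be the $F$-rank of $G'$. Then
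\begin{equation}\label{drec}
d(\gamma)=\rho+d(\gamma_1).
\end{equation}

The extended building of $G_1$ embeds in $\cB$, compatibly with the filtrations \cite{Ad,Yu}. Fixing a rational value of the central coordinate, we obtain a copy $\cB'\subset\cB$ of the building of $G'$. It has dimension $\rho$. The set
\[
\Omega=\{x\in\cB':\gamma\in\g_{x,s}\}=\{x\in\cB':\gamma_1\in\g'_{x,s}\}
\]
is non-empty and convex. For $x\in\Omega$, the image $\bar\gamma=\bar\gamma_0+\bar\gamma_1$ of $\gamma$ in $\g_x(s)$ is a Jordan decomposition. The derived centralizer of $\bar\gamma_0$ is the graded Lie algebra attached to $\g'$ at $x$.

Fix $x_0\in\Omega$. For large positive integers $R$ put
\[
\Omega_R=\{x\in\Omega:\g'_{x_0,2R}\subset\g'_{x,0}\}.
\]
These sets are bounded and convex, they exhaust $\Omega$, and $\Omega_{R+1}$ is a neighborhood of $\Omega_R$ in $\Omega$. Put $m_R(Y)=\max_{x\in\Omega_R}d_Y(x)$.

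Each $\Omega_R$ is a union of conjugates of polytopes taken from one finite list of rational polytopes. On each of them $d_Y$ is a minimum of affine roots of $G$. By linear programming there is an integer $N$, independent of $R$ and $Y$, such that $s$ and all finite values $m_R(Y)$ lie in $\frac1N\Z$.

We divide an alcove of $\cB'$ into cells by the hyperplanes on which an affine root of $G$ takes a value in $\frac1N\Z$. For a point $x$ of a cell $\sigma$, the conjugates of $\sigma$ contained in $\Omega$ form the affine Springer fiber $\cF_x(s,\gamma_1)$ for $G'$.

\subsection{Statement of the resolution}\label{resolution}
\emph{Suppose that $t<s$. Then $C^G(y,t,\gamma;\cK)$ has a finite filtration with graded pieces
\[
\bigoplus_{\dim\sigma=p}C_\sigma[p]\qquad(0\le p\le\rho).
\]
For $x\in\sigma$, the object $C_\sigma$ has an exhaustive increasing filtration indexed by the $\bG_x$-orbits in $\bG y$. Represent such an orbit by a point $y'$, choose an apartment containing $x$ and $y'$, and put $\mu=y'-x$. The corresponding graded piece is a twist of $C^{G'}(x,s,\gamma_1;i^*\cM)$, where
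\begin{equation}\label{M}
\cM=\Ind_{\mu,t-s}\Res_{-\mu,s-t}\cK
\end{equation}
and $i:\g'_x(s)\to\g_x(s)$ is the map $u\mapsto\bar\gamma_0+u$.}

In \eqref{M}, restriction is taken from $\g_{y'}(t)$ and induction is taken to $\g_x(s)$. The intermediate space is the same on both sides: it is the sum of the affine root spaces with $\psi(x)=s$ and $\psi(y')=t$. The proof occupies the rest of this section.

\subsection{The fiber as an exponential sum}\label{sum}
Let $\cZ$ be the space of triples $(y',v,Y)$ with
\[
y'\in\bG y,\qquad v\in\g_{y'}(t),\qquad Y\in\g_{y',-t}.
\]
Put $f=B(Y,\gamma)-B(Y,v)$, and pull $\cK$ back from the variable $v$. The group $\bG$ acts on $\cZ$, preserving $\cK$ and $B(Y,v)$.

To obtain varieties of finite type, we let $y'$ range over a bounded closed set and we take $Y$ modulo $\g_{y',M}$. For given bounds on $y'$ and $R$, we choose $M$ so large that $\g_{y',M}\subset\g_{x,(-s)+}$ for all $x\in\Omega_{R+1}$. Then $f$ and all the conditions imposed below are well defined. Increasing $M$ replaces each variety by an affine space bundle over it. We compensate by the twist corresponding to $\dim\g_{y,-t}/\g_{y,M}$. With this convention we write $C(Z)$ for $C(Z,\cK,f)$, when $Z$ is one of the subsets of $\cZ$ considered below.

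Summing over $Y$ imposes the condition that $\gamma$ lie in $\g_{y',t}$ and have image $v$. Therefore
\[
C(\cZ)=C^G(y,t,\gamma;\cK).
\]

For $c\ge0$ in $\frac1N\Z$ put
\[
Z_{c,R}=\{m_R(Y)\ge-s-c\},\qquad C_c=\varinjlim_RC(Z_{c,R}).
\]
The set $Z_{c,R}$ is closed, being a finite union of images under proper maps. Every bounded part of $\cZ$ lies in some $Z_{c,R}$, so $C(\cZ)=\varinjlim_cC_c$. The cone of $C_{c-1/N}\to C_c$ is the direct limit over $R$ of the objects $C(Z^\circ_{c,R})$, where
\[
Z^\circ_{c,R}=Z_{c,R}\setminus Z_{c-1/N,R+1}=\{m_R(Y)=m_{R+1}(Y)=-s-c\}.
\]

\subsection{Cancellation}\label{vanishing}
\emph{For $c>0$ we have $C(Z^\circ_{c,R})=0$.}

Apply \ref{families} to the convex algebraic sets $\{x\in\Omega_R:d_Y(x)=-s-c\}$. The term attached to a cell $\sigma$ is a sum over quadruples $(y',v,Y,x)$. Here $x\in\Omega_R$ is conjugate under $G'(F)$ to a fixed point of $\sigma$, and $d_Y$ has a local maximum on $\Omega$ at $x$, with value $-s-c$. We have used that a local maximum of a concave function is a global one.

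Whether $x$ is a local maximum depends on $Y$ only through its image $\bar Y\in\g_x(-s-c)$. This image is nilpotent. Indeed $d_Y(y')\ge-t>-s-c$, so $\bar Y$ has positive weights for the direction from $x$ to $y'$.

Suppose that $[\bar Y,\bar\gamma]=0$. Then $\bar Y$ commutes with the semisimple part $\bar\gamma_0$, and being nilpotent it lies in $\g'_x(-s-c)$. Apply (JM) to $\g'$. We get a direction $h$ in $\cB'$ for which $\bar Y$ has weight $2$, the element $\bar\gamma_1$ has weights $\ge0$, and $\bar\gamma_0$ has weight $0$. A small step from $x$ in this direction stays in $\Omega$ and increases $d_Y$. This contradicts the maximality of $x$.

Hence $[\bar Y,\bar\gamma]\ne0$, and there is $\xi\in\g_{x,c}$ with $B([\xi,Y],\gamma)=1$. This condition on $\xi$ involves only $\bar Y$. Let $\exp(a\xi)\in\bG_{x,c}$ act on $(y',v,Y)$, with $x$ fixed. It does not change $\bar Y$. Moreover
\[
\Ad(\exp(a\xi))Y\equiv Y+a[\xi,Y]\pmod{\g_{x,(-s)+}},
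\]
and $\gamma\in\g_{x,s}$ annihilates $\g_{x,(-s)+}$. So the action adds $a$ to $f$.

Since $x$ ranges over a bounded set, the limit defining our term may be taken over the closed subsets on which the distance from $x$ to $y'$ is at most a given number. These subsets are stable under the actions just constructed. Each of them contributes zero by \ref{exp}(1), applied to the map to the variety of pairs $(x,\bar Y)$. This proves the claim.

\subsection{The remaining terms}\label{terms}
By \ref{sum} and \ref{vanishing} we have $C(\cZ)=C_0$. Apply \ref{families} to the sets $\{x\in\Omega_R:Y\in\g_{x,-s}\}$, and pass to the limit over $R$. We obtain the first filtration of \ref{resolution}. The object $C_\sigma$ is the exponential sum over quadruples $(y',v,Y,x)$, where $x\in\Omega$ is conjugate to a fixed point of $\sigma$ and
\[
Y\in\g_{x,-s}\cap\g_{y',-t}.
\]

Filter this space by the relative position of $x$ and $y'$, using a total order that refines the Bruhat order. On each stratum $Y$ runs over a vector bundle. Summing over $Y$ imposes the condition
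\[
\gamma-v\in\g_{x,s+}+\g_{y',t+}.
\]
Decompose this condition into affine root spaces, in an apartment containing $x$ and $y'$. It says that $\gamma$ and $v$ have the same component for every $\psi$ with $\psi(x)\le s$ and $\psi(y')\le t$. We have $\gamma\in\g_{x,s}$, and $\psi(y')-\psi(x)$ is the weight of $\mu=y'-x$ on the root space of $\psi$. So the condition is equivalent to the following three:
\begin{enumerate}
\item $\bar\gamma\in\g_x(s)^{\mu\ge t-s}$;
\item $v\in\g_{y'}(t)^{-\mu\ge s-t}$;
\item $\bar\gamma$ and $v$ have the same image in the common quotient of these two spaces.
\end{enumerate}

Taking the direct image with proper supports along $v$ produces the stalk of $\Res_{-\mu,s-t}\cK$ at the image of $\bar\gamma$. The group $\bG_x\cap\bG_{y'}$ acts on the space in (1) through $P_\mu\subset H_x$, and on the common quotient through the Levi quotient of $P_\mu$. So, as $y'$ runs over its $\bG_x$-orbit, the resulting complex is pulled back along
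\[
\bG_x/(\bG_x\cap\bG_{y'})\to H_x/P_\mu .
\]
This map is an iterated affine space bundle, and the direct image along it contributes only a twist. The direct image along $H_x/P_\mu$ then produces the stalk of $\cM$ at $\bar\gamma$.

The calculation is $\bG_x$-equivariant, and it uses $\gamma$ only through $\bar\gamma\in\g_x(s)$. It therefore holds in the family in which $x$ runs over $\cF_x(s,\gamma_1)$. Since $G'$ fixes $\gamma_0$, the complex obtained on this family is the one defined by $i^*\cM$. This completes the proof of \ref{resolution}.

\section{Bounds on weights}

\subsection{Induction on the rank}\label{induction}
\emph{Let $G$ be a simply connected semisimple group over $F$. Let $\gamma\in\g$ be regular semisimple, with all root valuations $>t$. If $\cK$ is $m$-bounded, then $C^G(y,t,\gamma;\cK)$ has defect $\le m+d(\gamma)$.}

If $G$ is trivial, then the fiber is a point and $\cK=\Res_{0,1}\cK$, so there is nothing to prove. Otherwise apply \ref{resolution}, and consider a cell $\sigma$ of dimension $p$.

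Since $s-t>0$, the complex $\Res_{-\mu,s-t}\cK$ has weights $\ge-m$. Since $t-s<0$, it follows from \ref{resind} that $\cM$ has weights $\ge-m$ and nilpotent singular support. By \ref{slice} the same is true of $i^*\cM$ near the nilpotent cone of $\g'_x(s)$.

Every affine root of $G'$ that takes the value $0$ or $s$ at $x$ is constant on $\sigma$. So the directions along $\sigma$ define a $p$-dimensional central torus in the reductive quotient of $G'$ at $x$, and this torus acts trivially on $\g'_x(s)$. That reductive quotient has rank $\rho$. By \ref{weights}, the complex $i^*\cM$ is $(m+\rho-p)$-bounded.

The root valuations of $\gamma_1$ are $>s$, and $G'$ has smaller absolute rank than $G$. By induction each graded piece of $C_\sigma$, and hence $C_\sigma$ itself, has defect $\le m+\rho-p+d(\gamma_1)$. Therefore $C_\sigma[p]$ has defect $\le m+\rho+d(\gamma_1)$. This equals $m+d(\gamma)$ by \eqref{drec}.

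\subsection{Proof of Theorem \ref{A}}\label{proofA}
Let $G$ be as in the introduction. We may suppose that the fiber is non-empty. Then the central component of $\gamma$ lies in $\g_{y,t}$, and all root valuations are $\ge t$. The intersection of $\cF_y(t,\gamma)$ with a connected component of $\bG/\bG_y$ is an affine Springer fiber for the simply connected cover of the derived group. So we may take $G$ to be simply connected.

Decrease $t$ slightly. The lattice $\g_{y,t}$ does not change, the space $\g_y(t)$ becomes $0$, and all root valuations become $>t$. The constant complex $\Q$ on the zero space is $0$-bounded. By \ref{induction}, $H_i$ has weights $\le-i+d(\gamma)$. The lower bound $-i$ holds because the fiber is ind-projective.

\subsection{Hodge numbers}
Starting from $\cK=\Q$, apply \ref{resolution} repeatedly until the group is trivial. This takes at most $r$ steps. Every complex that occurs is the direct image with proper supports of a constant sheaf, and each step increases the dimension of the fibers by at most $2\dim G$. So the homology of any affine Springer fiber is built from twists of the Borel--Moore homology of varieties of dimension at most $2r\dim G$. In particular its Hodge types $(p,q)$ satisfy $|p-q|\le2r\dim G$.

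\section{Hodge types for $GL(n)$}

\subsection{Cyclic quivers}\label{quivers}
Call a complex over a point, or a direct limit of such, \emph{Tate} if all its Hodge numbers are of type $(p,p)$. This property is preserved by cones, shifts, twists, duals, tensor products and direct limits.

Let $\tilde G$ be a product of restrictions of scalars of general linear groups, with $s$ rational. At any point $x$ of its building, $V=\tilde\g_x(s)$ is the space of representations, of a fixed dimension vector, of a disjoint union of oriented cycles. The reductive quotient $H$ is the corresponding product of general linear groups. The dual $V^*$ has the same form. There are finitely many nilpotent orbits. All stabilizers are connected, being unit groups of algebras.

Let $O$ be a nilpotent orbit, and let $\nu$ be the filtration by the kernels of the powers of a point of $O$. The space $V^{\nu>0}$ consists of the maps carrying each kernel into the preceding one. The proper map $H\times^{P_\nu}V^{\nu>0}\to V$ has image $\bar O$ and is an isomorphism over $O$. Let $\cP_O$ be the direct image of the constant sheaf.

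\subsection{Nilpotent vectors}\label{nilp}
\emph{If $v\in V$ is nilpotent, then the cohomology of $\Hess(\mu,c,v)$ is Tate, for all $\mu$ and $c$.}

The complexes $\Ind_{\mu,c}\Q$ and $\cP_O$ are pure, and they are equivariant for $H$ and for scaling. Their stalks at nilpotent points are pure, by Springer's argument \cite{Sp}: restrict to a graded Slodowy slice and use its contracting action of $\mathbf G_m$.

Let $O$ be the orbit of $v$, and consider the stack
\[
\mathcal X=\bigl((H\times^{P_\mu}V^{\mu\ge c})\times_V(H\times^{P_\nu}V^{\nu>0})\bigr)/H.
\]
The double cosets of $P_\mu$ and $P_\nu$ stratify $\mathcal X$ by quotients of vector spaces by connected linear groups. So $H_c^*(\mathcal X)$ is Tate.

Now stratify $\mathcal X$ by the nilpotent orbits in $V$ instead. The contribution of an orbit is the tensor product of the two stalks with the compactly supported cohomology of the classifying stack of the stabilizer. All these contributions are pure, so all connecting maps vanish, and each contribution is a subquotient of $H^*_c(\mathcal X)$. The stalk of $\cP_O$ on $O$ is $\Q$. Hence the stalk of $\Ind_{\mu,c}\Q$ at $v$ is Tate.

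\subsection{Generators}\label{generators}
\emph{Every $H$-equivariant complex on $\cN$ with Tate stalks lies in the triangulated category generated by the objects $\cP_O\otimes E$, with $E$ a Tate Hodge structure.}

Here $E$ may be mixed. On each orbit the cohomology sheaves of such a complex are constant, since stabilizers are connected. So it suffices to treat the extension by zero of $\Q_O$. This differs from $\cP_O$ by a complex supported on smaller orbits, whose stalks are Tate by \ref{nilp}. We conclude by induction on the dimension of $O$.

\subsection{Arbitrary vectors}\label{arbitrary}
\emph{If $c\le0$, then the cohomology of $\Hess(\mu,c,v)$ is Tate for every $v\in V$.}

First let $c=0$. The variety then consists of flags of subrepresentations, and we may assume that the quiver is a single cycle, of length $l$ say. Every subrepresentation splits along the generalized eigenspaces of $v^l$. So the variety is a disjoint union of products, with one factor for each eigenvalue. The factor for the eigenvalue $0$ is covered by \ref{nilp}. On the generalized eigenspace for $a\ne0$, the map $v$ identifies the spaces at all vertices. The corresponding factor is a variety of flags stable under the nilpotent operator $v^l-a$, and it is covered by \ref{nilp} for the cycle of length one.

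In general, consider the functor $\Phi(\cP)=C(V^*,\cP,B(v,\cdot))$ on equivariant complexes on $V^*$. Let $\cP$ be the direct image of the constant sheaf on $H\times^{P_\mu}(V^*)^{\mu>-c}$. Summing over the fibers of this vector bundle shows that $\Phi(\cP)$ is a twist of the homology of $\Hess(\mu,c,v)$. Since $-c\ge0$, the complex $\cP$ is supported on the nilpotent cone, and its stalks are Tate by \ref{nilp}. In the same way $\Phi(\cP_O)$ is a twist of the homology of $\Hess(\nu,0,v)$, which we have just shown to be Tate. Hence $\Phi(\cP)$ is Tate by \ref{generators}.

\subsection{Proof of Theorem \ref{B}}
By the reduction in \ref{proofA} it suffices to treat the derived group $G$ of a group $\tilde G$ as in \ref{quivers}. We may also assume that $\g_y(t)=0$, that $\cK=\Q$, and that $t<s$. We use induction on the absolute rank of $G$. The centralizer $\tilde G'$ of $\gamma_0$ in $\tilde G$ is again a product of restrictions of scalars of general linear groups, and its derived group is $G'$.

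In \ref{resolution} we now have $\cM=\Ind_{\mu,t-s}\Q$. This complex is equivariant for the reductive quotient of $\tilde G$ at $x$, and its stalks are Tate by \ref{arbitrary}. Only the restriction of $i^*\cM$ to the nilpotent cone enters into $C^{G'}(x,s,\gamma_1;i^*\cM)$. That cone is the same for $G'$ and for $\tilde G'$. By \ref{generators}, applied to $\tilde G'$, it is enough to show that $C^{G'}(x,s,\gamma_1;\cP_O)$ is Tate for every nilpotent orbit $O$.

Let $\nu$ be the filtration attached to $O$, and take $0<\eta'\ll\eta\ll1$. The inverse images of $P_\nu$ and of $\g'_x(s)^{\nu>0}$ are the parahoric subgroup attached to $x+\eta\nu$ and the lattice $\g'_{x+\eta\nu,s+\eta'}$. By proper base change, $C^{G'}(x,s,\gamma_1;\cP_O)$ computes the homology of the affine Springer fiber $\cF_{x+\eta\nu}(s+\eta',\gamma_1)$ for $G'$. This is Tate by induction, which completes the proof.

\end{document}
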